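\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\wM}{{\widetilde M}}
\newcommand{\wA}{\widetilde A}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1.} {\sl #2}\par\smallskip}

\begin{document}

\title[Preparation in arbitrary coordinates]{Weierstrass preparation in arbitrary coordinates and Noetherianity of quasi-analytic Denjoy-Carleman rings}
\author{Claude}
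\date{Autonomous unpublished manuscript}

\begin{abstract}
In four or more variables, every non-analytic quasi-analytic Denjoy-Carleman ring contains a nonzero germ that no change of coordinates turns into a unit times a Weierstrass polynomial, even within a prescribed wider quasi-analytic class. In two or three variables, all nonzero germs can be prepared after a change of coordinates exactly when the ring is Noetherian. We characterize the Noetherian rings in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C^M$ be a quasi-analytic Denjoy-Carleman class. Throughout, such classes are assumed to be stable under differentiation and strictly larger than the analytic class. Childress \cite{Ch} showed that Weierstrass division fails in the ring of germs $C^M_{n,0}$ for $n\ge2$. Acquistapace, Broglia, Bronshtein, Nicoara and Zobin \cite{ABBNZ} proved that Weierstrass preparation fails too, even if the factors may be taken in a given wider quasi-analytic class. Parusi\'nski and Rolin \cite{PR} showed that preparation in three variables fails in every non-analytic quasi-analytic system.

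These results concern a fixed system of coordinates. The counterexample $f(t^2)-x$ of \cite{ABBNZ} cannot be prepared with respect to $t$, but it is already a polynomial in $x$. In the classical applications of preparation, such as the proof of Noetherianity, one is free to choose the coordinates. Our main result is that this freedom does not restore the theorem.

\begin{Theorem}\label{main}
Let $C^M\subset C^\wM$ be quasi-analytic classes.
\begin{enumerate}
\item For $n\ge2$ there is a real germ in $C^M_{n,0}$, with a nondegenerate minimum at $0$, that cannot be prepared in $C^\wM$ in any real analytic coordinates.
\item For $n\ge4$ there is a nonzero real germ in $C^M_{n,0}$ that cannot be prepared in $C^\wM$ in any coordinates of class $C^\wM$.
\end{enumerate}
\end{Theorem}

The germ in (1) is regular of order $2$ in every direction, so (1) contains the main theorem of \cite{ABBNZ}. The bound $n\ge4$ in (2) is optimal. To describe the remaining dimensions, write $M=\{m_k\}$ and $h(t)=\inf_k m_kt^k$, and consider the condition
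\begin{equation}\tag{G}
\forall\,\beta\in(0,1)\ \ \exists\, R>1:\qquad h(t)^{\exp(-t^{-\beta})}\le h(Rt)\quad\text{for all small }t>0.
\end{equation}
It says that the scale-growth conditions $(G_\beta)$ of Belotto da Silva and Kiro \cite{BK} hold for all $\beta<1$. They show that it holds for $m_k=(\log(k+e))^{ak}$, $0<a\le1$, and that it fails for some quasi-analytic classes.

\begin{Theorem}\label{class}
Let $n\ge2$. Every nonzero germ of $C^M_{n,0}$ can be prepared in $C^M$ in suitable coordinates of class $C^M$ if and only if $n\le3$ and $M$ satisfies {\rm(G)}.
\end{Theorem}

Two further results lie behind these theorems. The first is a non-extension theorem in which the half-line of \cite{ABBNZ} is replaced by all non-real curves at once.

\begin{Theorem}\label{nonext}
Let $C^M\subset C^\wM$ be quasi-analytic classes. There is a real $\Psi\in C^M(\R^n)$, with a nondegenerate minimum $\Psi(0)=0$, that has the following property. If $\gamma:(\R,0)\to(\C^n,0)$ is of class $C^\wM$ and the formal composite $\Psi\circ\gamma$ is the Taylor series of a germ of class $C^\wM$, then $\gamma$ is real.
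\end{Theorem}

The second settles the Noetherianity problem for these rings, raised in \cite{Ch}, \cite[\S6]{BM} and \cite{Th}.

\begin{Theorem}\label{noeth}
For each $n\ge2$ the following are equivalent:
\begin{enumerate}
\item $M$ satisfies {\rm(G)};
\item $C^M_{n,0}$ is Noetherian;
\item for every $k\ge1$, each germ of $C^M_{2,0}$ that is formally divisible by $x_2-ix_1^k$ is divisible by it in $C^M_{2,0}$.
\end{enumerate}
\end{Theorem}

The closest earlier work is \cite{BK}. It proves $(1)\Rightarrow(2)$ for $n=2$, and it constructs special sequences $M$ for which (2) fails. What is new in Theorem \ref{noeth} is Noetherianity for all $n\ge3$, and the necessity of (G) for an arbitrary sequence. The idea of propagating the smallness of holomorphic approximants along a complex zero set, with (G) absorbing the loss, appears in \cite{BK} for plane analytic curves. So does the use of cut-off functions to produce non-closed ideals. The argument there reaches non-analytic germs through finite determinacy, which also essentially gives the positive part of Theorem \ref{class} for $n=2$. In higher dimensions the zero set cannot be assumed analytic. We parametrize it instead by resolving a real set in $2n+1$ variables, one of which is the scale of approximation.

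\begin{Remark}
Two older preprints contain negative claims. The general non-Noetherianity announced in \cite{Ni} is already incompatible with \cite{BK}. The argument of \cite{El}, for a union of classes, rests on descent under $x_1\mapsto x_1^d$. It obtains this only on an orthant, and for two-sided germs it is false by \cite{ABBNZ}.
\end{Remark}

Section 2 collects standard tools. Sections 3 and 4 deduce Theorems \ref{main} and \ref{class} from Theorems \ref{nonext} and \ref{noeth}. Theorem \ref{noeth} is proved in Sections 5--7, and the function $\Psi$ is constructed in Section 8.

\section{Preliminaries}

{\it Denjoy-Carleman classes.} We assume that $m_0=1$ and that the quotients $\mu_k=m_k/m_{k-1}$ satisfy, for some constant $H$,
$$1\le\mu_1\le\mu_2\le\cdots\to\infty,\qquad \mu_k\le H^k,\qquad \sum_k\frac1{k\mu_k}=\infty .$$
The same is assumed of $\wM=\{\widetilde m_k\}$. A smooth function is of class $C^M$ if locally $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!\,m_{|\alpha|}$. As in \cite{ABBNZ}, functions are complex-valued unless called real. We write $A_n=C^M_{n,0}$ and $\wA_n=C^\wM_{n,0}$, and view these rings inside $\F_n=\C[[x_1,\dots,x_n]]$. The index $n$ is often omitted. The letters $C,c$ denote positive constants that may change from line to line.

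The class $C^M$ is closed under differentiation, composition and division by a coordinate, and it satisfies the implicit function theorem; see \cite{BM,Th}. Hence $A$ is a Henselian local ring with maximal ideal $\m=(x_1,\dots,x_n)$, and $A/\m^k=\F/\m^k\F$. An ideal $I\subset A$ is \emph{closed} if $I=I\F\cap A$. By Krull's intersection theorem, $I$ is closed whenever $A/I$ is Noetherian. The \emph{dimension} of $I$ means $\dim\F/I\F$, taken to be $-1$ for $I=A$.

\medskip
{\it Preparation.} A germ $g$ is \emph{prepared in $C^\wM$ in the coordinates $\Phi$}, where $\Phi$ is a germ of diffeomorphism of $(\R^n,0)$, if $g\circ\Phi(u,v)=U(u,v)P(u,v)$ with $U$ a unit of $\wA_n$ and $P\in\wA_{n-1}[v]$ distinguished. Distinguished means monic with $P(0,v)=v^{\deg P}$. Every $P\in\wA_{n-1}[v]$ with $P(0,v)\ne0$ is a unit times a distinguished polynomial: apply the holomorphic preparation theorem to the polynomial with indeterminate coefficients, and substitute.

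\medskip
{\it Three known lemmas.} The first is resolution of singularities \cite[\S5]{BM}, applied to the product of the given functions and their nonzero differences; compare \cite[Lemma 4.7]{BM88}.

\begin{Lemma}\label{res}
Given finitely many nonzero real germs in $A_n$, there is a proper surjective $C^M$ map $\varphi$ from an $n$-dimensional $C^M$ manifold onto a neighborhood of $0$ with the following property. Each point of the manifold is the center of a chart in which the pulled-back functions are monomials times units, and these monomials are totally ordered by divisibility.
\end{Lemma}

The second is Tougeron's implicit function theorem \cite[Ch.~III]{To}.

\begin{Lemma}\label{toug}
Let $\Theta(x,y)$ be a real $C^M$ germ with values in $\R^k$, and let $\mathfrak d\subset A$ be generated by the $k\times k$ minors $d_i$ of $\partial_y\Theta(x,0)$. If $\Theta(x,0)$ has entries in $\m^2\mathfrak d^2$, then $\Theta(x,y(x))=0$ for some real $y$ with entries in $\m^2$.
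\end{Lemma}
\begin{proof}
Write $\Theta(x,0)=\sum d_id_jc_{ij}$ with real $c_{ij}$ having entries in $\m^2$. Choose real matrices $N_i$ over $A$ with $\partial_y\Theta(x,0)N_i=d_i\,\mathrm{Id}$. For $y=\sum d_jN_iu_{ij}$ we get $\Theta=\sum d_id_j(c_{ij}+u_{ij}+Q_{ij}(x,u))$, with $Q_{ij}$ of order at least two in $u$. Solve $c+u+Q=0$ by the ordinary implicit function theorem.
\end{proof}

For the third, compare \cite{Th2}.

\begin{Lemma}\label{alg}
If $y\in\C[[t]]$ is algebraic over $\wA_1$, then $y\in\wA_1$.
\end{Lemma}
\begin{proof}
Take $R\in\wA_1[Y]$ with $R(y)=0$ and $R'(y)$ of finite order $k$. Write $y=y_0+t^{k+1}z$ with $y_0$ a polynomial and $z(0)=0$. The implicit function theorem applies to $t^{-2k-1}R(y_0+t^{k+1}Z)\in\wA_1[Z]$.
\end{proof}

\section{Failure of Preparation in All Coordinates}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Take $\Psi$ from Theorem \ref{nonext}, and suppose $\Psi\circ\Phi=UP$ with $\Phi$ analytic. The series $\Psi\circ\Phi(t,0,\dots,0,v)$ begins with a positive definite quadratic form. It therefore has a root $v(t)=bt+\cdots\in\C[[t]]$ with $b\notin\R$. This is a root of $P(t,0,\dots,0,v)$, so $v\in\wA_1$ by Lemma \ref{alg}. Then $\gamma(t)=\Phi(t,0,\dots,0,v(t))$ is a non-real curve of class $C^\wM$ with $\Psi\circ\gamma=0$, a contradiction.
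\end{proof}

For (2) we encode the coordinates and $\Psi$ as cross-ratios, a device that goes back to Whitney \cite{Wh}.

\begin{proof}[Proof of Theorem \ref{main}(2)]
First let $n=4$. Put $w_1=x_1+ix_2$, $w_2=x_3+ix_4$, $a_0=1$, $a_j=j+1+x_j$ for $1\le j\le4$, and $a_5=6+\Psi$. Define
$$f=\phi\bar\phi,\qquad \phi=w_1w_2\prod_{j=0}^5(w_1-a_jw_2).$$
Let $\Sigma=\{w_1=w_2=0\}\subset\C^4$, so that $\Sigma\cap\overline\Sigma=\{0\}$. Suppose that $f\circ\Phi=UP(u,v)$, with all data of class $C^\wM$.

An \emph{arc} is a tuple of elements of $t\C[[t]]$. The order of a series along an arc is the least order of a derivative that does not vanish on it. The eight factors of $\phi$ have nonzero differentials, and any two of them generate $(w_1,w_2)$. Hence $f$ has order at least $3$ exactly along the arcs contained in $\Sigma$ or in $\overline\Sigma$.

Take the resultant in $v$ of $P$ and $\sum_{|\alpha|\le2}T_\alpha\partial^\alpha P$, as a polynomial in indeterminates $T_\alpha$. Let $R\in\wA_3$ be the sum of the squared moduli of its coefficients. By Puiseux's theorem, a real arc $u(t)$ satisfies $R\circ u=0$ if and only if $P$ has order at least $3$ along some arc $(u(t^d),v(t))$.

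\step1{$R$ vanishes on a nonzero real arc.}
Regard $u=(u_1,u_2,u_3)$ as a function of $x$. The map $\Im:\Sigma\to\R^4$ is bijective. So $\Im u|_\Sigma=0$ is a system of three real formal equations in four real variables, with independent linear parts. It defines an arc $\gamma_0$ in $\Sigma$ with tangent vector $\zeta\ne0$ such that $\Im\zeta$ spans $\ker du(0)$. Since $\Sigma\cap\overline\Sigma=\{0\}$, the vectors $\Re\zeta$ and $\Im\zeta$ are independent. Thus $u\circ\gamma_0$ is real and nonzero, and $R$ vanishes on it.

\step2{$R$ vanishes on a nonzero real arc of class $C^\wM$.}
We may assume $R\ne0$. Apply Lemma \ref{res} to $R$ and $|u|^2$, and consider charts centered over $0$. If in each of them every coordinate dividing $R$ also divides $|u|^2$, then properness gives $R\ge c|u|^K$ near $0$ for some $K$. This contradicts Step 1. So in some chart a coordinate, say $t_1$, divides $R$ but not $|u|^2$. The image of $t\mapsto(0,t,t)$ is the required arc.

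\step3{The contradiction for $n=4$.}
By Step 2 and Lemma \ref{alg}, $P$ has order at least $3$ along a nonzero arc $\sigma=(u(t^d),v(t))$ with entries in $\wA_1$ and $u$ real. All derivatives of $P$ along $\sigma$ therefore lie in $\wA_1$. By symmetry we may assume that the formal arc $\gamma=\Phi\circ\sigma$ lies in $\Sigma$.

The initial form of $P$ along $\sigma$ is a homogeneous polynomial over $\wA_1$. So each of its linear factors over $\C((t))$ is proportional to a form with coefficients algebraic over $\wA_1$. Among these factors are the pull-backs by $d\Phi(\sigma)$ of
$$dw_1,\quad dw_2,\quad dw_1-(a_j\circ\gamma)\,dw_2\qquad(0\le j\le5).$$
Cross-ratios in a pencil are invariant under linear maps, so each $a_j\circ\gamma$ is algebraic over $\wA_1$. By Lemma \ref{alg}, $\gamma$ and $\Psi\circ\gamma$ are of class $C^\wM$. Theorem \ref{nonext} makes $\gamma$ real. Then $\gamma$ lies in $\Sigma\cap\overline\Sigma=\{0\}$, which is absurd.

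\step4{The case $n>4$.}
View $f$ as a function on $\R^n$, and suppose it is prepared in coordinates $(u,v)$. It vanishes on $Z=\{x_1=\dots=x_4=0\}$ but not on the $v$-axis. Hence there are points $b\in Z$ arbitrarily near $0$ at which $\partial/\partial v$ is not tangent to $Z$. Choose an affine $3$-plane $\Lambda$ through $u(b)$ such that $x_1,\dots,x_4$ are coordinates on $\{u\in\Lambda\}$ near $b$. On this submanifold $f(x_1,\dots,x_4)$ is a unit times a monic polynomial in $v-v(b)$. This gives a preparation in four variables, contrary to Step 3.
\end{proof}

\section{Preparation in Dimensions Two and Three}

Theorem \ref{noeth} has the following consequence. That it would follow from Noetherianity was noted in \cite{Ni}.

\begin{Corollary}\label{artin}
Under {\rm(G)}, $A_n$ is an excellent regular local ring with the Artin approximation property. In particular, radical ideals of $A_n$ generate radical ideals of $\F_n$, and $A_n$ is algebraically closed in $\F_n$.
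\end{Corollary}
\begin{proof}
The ring is Noetherian with completion $\F_n$, hence regular. An $n$-dimensional regular local $\C$-algebra with residue field $\C$ and $\C$-derivations satisfying $D_ix_j=\delta_{ij}$, $1\le i,j\le n$, is excellent \cite[Theorem 102]{Ma}. In an excellent Henselian local ring containing $\mathbb Q$, formal solutions of polynomial systems can be approximated to any order by solutions in the ring \cite{Ro}. The last assertion follows because a nonzero polynomial has finitely many roots.
\end{proof}

\begin{Lemma}\label{finite}
Assume {\rm(G)}. Let $p=(p_1,p_2)$ be polynomials generating the ideal of a reduced curve germ $\Gamma\subset(\C^3,0)$. For a dense set of real linear coordinate systems, $A_3/(p)$ is a finite $A_2$-module.
\end{Lemma}
\begin{proof}
The graph of $\Im z/|\Im z|$ over $\Gamma\setminus\R^3$ is semianalytic of dimension two. So the limits of $\Im z/|\Im z|$ as $z\to0$ form a set of dimension at most one. Choose the $x_3$-axis outside this set and otherwise generic. Then, near $0$, the map $\pi(z)=(z_1,z_2)$ is injective on $\Gamma$ and
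\begin{equation}\label{im}
|\Im z|\le C|\Im\pi(z)|\qquad(z\in\Gamma).
\end{equation}
Let $q$ be a reduced equation of $\pi(\Gamma)$, which we may assume regular in $z_2$.

We use the Ohsawa--Takegoshi--Manivel theorem \cite{De} in the following form. Let $\Omega$ be a pseudoconvex open subset of a fixed small ball. A holomorphic function $w$ on $Y=\Omega\cap\{q=0,\ dq\ne0\}$ has a holomorphic extension $W$ with $\int_\Omega|W|^2\le C\int_Y|w|^2|dq|^{-2}$, provided the last integral is finite. The constant does not depend on $\Omega$.

Let $g\in A_3$, and let $g_\delta$ be a coherent family approximating it, as in Lemma \ref{approx} below. By \eqref{im}, $g_\delta\circ\pi^{-1}$ is defined on the intersection of $\pi(\Gamma)$ with a tube $T_\delta\subset\C^2$. Extend $\partial_2q\cdot(g_\delta-g_{2\delta})\circ\pi^{-1}$ to $T_\delta$. These extensions are negligible on smaller tubes. Extend also $\partial_2q\cdot g_{\delta_0}\circ\pi^{-1}$ for one initial $\delta_0$, and take partial sums. We obtain a coherent family $W_\delta$ with $W_\delta\circ\pi=\partial_2q\cdot g_\delta$ on $\Gamma$ near $0$. Let $W\in A_2$ be its limit.

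Ideals of $\F_3$ are closed under coefficientwise convergence, so $W\circ\pi-g\,\partial_2q\in(p)\F_3\cap A_3=(p)$. Also, $\partial_2q$ is not a zero divisor modulo $(p)$. Multiplication by it therefore embeds $A_3/(p)$ in the cyclic $A_2$-submodule generated by $1$. Since $A_2$ is Noetherian, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The case $n\ge4$ is covered by Theorem \ref{main}.

\step1{If {\rm(G)} fails, some nonzero germ cannot be prepared.}
By Theorem \ref{noeth} there are $\phi=x_2-ix_1^k$ and $g\in(\phi\F\cap A)\setminus\phi A$. Put
$$f=\phi^2+g-\phi\,\partial_2g+\tfrac12\phi^2\partial_2^2g,\qquad\text{so that}\qquad \partial_2f=\phi\,(2+\tfrac12\phi\,\partial_2^3g).$$
Formally, $f$ is $\phi^2$ times a unit. If $f=UP$ in some coordinates, then $P=Q^2$, where $Q$ is the formal Weierstrass polynomial of $\phi$. The coefficients of $Q$ are polynomials in those of $P$, so $Q\in A$. In the original coordinates $\partial_2Q$ is a unit, so $\partial_2f$ is $Q$ times a unit. Hence $QA=\phi A$. This gives $f\in\phi A$ and then $g\in\phi A$, a contradiction.

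\step2{If {\rm(G)} holds and $n\le3$, every real formally reduced $f\in\m$ can be prepared.}
Let $J$ be the Jacobian ideal of $f$ and let $I=\m^2J^2$. It has dimension at most $n-2$. We claim that in suitable coordinates $A_n/I$ is finite over $A_{n-1}$ and the $x_n$-axis is not in the tangent cone of $f$. For $n=2$ this is clear.

Let $n=3$. The ideal $\sqrt I$ has real generators and remains radical in $\F_3$. Lemma \ref{bertini} below gives real $p_1,p_2\in\sqrt I$ such that $p_1$, $p_2$ and the $2\times2$ minors of their Jacobian matrix generate an ideal containing a power of $\m$. Thus $p$ defines a reduced formal curve. Let $p^*$ be a Taylor polynomial of $p$ of high degree. Apply Lemma \ref{toug} to $(\mathrm{Id}+Y)p(x+y)-p^*(x)$, the unknowns being $y$ and the $2\times2$ matrix $Y$. After a $C^M$ change of coordinates we may thus assume that $p$ is polynomial. As $I$ contains a power of $(p)$, Lemma \ref{finite} proves the claim.

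By Nakayama's lemma the powers of $x_n$ generate $A_n/I$ over $A_{n-1}$. Taking real parts, we find a real $f^*\in A_{n-1}[x_n]$ with $f-f^*\in I$. Lemma \ref{toug}, applied to $f(x+y)-f^*(x)$, gives $f\circ\Phi=f^*$ with $\Phi$ tangent to the identity. Hence $f^*(0,x_n)\ne0$, and $f^*$ is a unit times a distinguished polynomial $P$.

\step3{The general case.}
Let $0\ne g\in\m$. The ring $A$ is factorial, so the radical of $(g\bar g)$ is principal. Being invariant under conjugation, it has a real generator $f$, which is formally reduced by Corollary \ref{artin}. In the coordinates of Step 2, the formal Weierstrass polynomial $Q$ of $g$ divides a power of $P$. Its coefficients are integral over $A_{n-1}$, so they lie in $A_{n-1}$. Finally, $g\F=Q\F$ implies $gA=QA$, because all ideals are closed.
\end{proof}

\section{From Division to Noetherianity}

In Theorem \ref{noeth}, $(2)\Rightarrow(3)$ is immediate, since $A_2$ is a quotient of $A_n$. Here we deduce $(1)\Rightarrow(2)$ from the next proposition, which is proved in Section 6. For $f=(f_1,\dots,f_r)$, write $\Delta=\det(\partial_jf_i)_{i,j\le r}$.

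\begin{Proposition}\label{div}
Assume {\rm(G)}. Let $1\le r<n$, and let $f_1,\dots,f_r\in\m$ be such that $(f,\Delta)$ has dimension less than $n-r$. Then $\Delta^N(f\F\cap A)\subset fA$ for some $N$.
\end{Proposition}

We use the Jacobian criterion in $\F$ \cite[\S40]{Ma}: elements of a prime $Q$ are independent in $Q\F_Q/Q^2\F_Q$ if and only if their gradients are independent modulo $Q$. The \emph{rank} of a set of series at $Q$ means the rank of their gradients modulo $Q$.

\begin{Lemma}\label{rank}
Let $P\subset\F$ be prime, and let $\p=P\cap A$ have rank $r$ at $P$. Suppose $f_1,\dots,f_r\in\p$ and $\Delta\notin P$. Then $\p\F_Q=f\F_Q$ for every prime $Q\supset\p$ of $\F$ with $\Delta\notin Q$. In particular, if $P$ is minimal over $\p\F$, then $r$ is the height of $P$.
\end{Lemma}
\begin{proof}
For $j>r$, let $X_jg$ be the Jacobian determinant of $(f,g)$ with respect to $x_1,\dots,x_r,x_j$. These derivations kill $f$ and map $\p$ into $P\cap A=\p$. So they act on the regular local ring $S=\F_Q/f\F_Q$ and preserve the proper ideal $\p S$. By the Jacobian criterion, suitable $S$-linear combinations of them are dual to a regular system of parameters of $S$. One of these combinations would lower the order of a nonzero element of least order in $\p S$. Hence $\p S=0$.
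\end{proof}

The next lemma is a local Bertini theorem; compare \cite{Fl}.

\begin{Lemma}\label{bertini}
Let $1\le r<n$ and $d=n-r$. Suppose $e_1,\dots,e_m\in\m$ generate an ideal of dimension at most $d$, and have rank $r$ at every $d$-dimensional prime of $\F$ containing them. Then there are real linear combinations $f_1,\dots,f_r$ of the $e_j$ such that, after a real linear change of variables, $(f,\Delta)$ has dimension less than $d$.
\end{Lemma}
\begin{proof}
Let $f_i=\sum\lambda_{ij}e_j$. For almost every real $\lambda$, $f$ has rank $r$ at the finitely many primes in the statement, and the $\lambda_{ij}$ are algebraically independent over the countable field generated by the coefficients of the $e_j$. The derivations $\partial/\partial\lambda_{ij}$ over that field extend to $\C$. They act on $\F$ coefficientwise and send $f_k$ to $\delta_{ik}e_j$. So if a prime $Q$ contains $f$ but omits some $e_j$, then the $f_i$ are independent in $Q\F_Q/Q^2\F_Q$.

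It follows that $f$ has rank $r$ at every minimal prime of $f\F$, and that these primes have dimension $d$. In generic real linear coordinates, $\Delta$ belongs to none of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noeth}, $(1)\Rightarrow(2)$]
Every ideal of $A$ has a finitely generated subideal with the same extension to $\F$. It therefore suffices to prove that all ideals are closed.

Suppose not. Choose a non-closed ideal $I$ of least dimension $d$, with $I\F$ maximal subject to this. Since $I\neq0$, we have $d<n$. An ideal of dimension at most $0$ contains a power of $\m$ by Nakayama's lemma, so $d\ge1$. Call an ideal \emph{good} if its dimension is less than $d$ or its extension strictly contains $I\F$. Good ideals are closed, and hence also finitely generated.

Among the finitely many ideals $P\cap A$, with $P\supset I\F$ a prime of dimension $d$, choose a maximal one $\p=P\cap A$. Every $d$-dimensional prime over $\p\F$ contracts to $\p$. By Lemma \ref{rank}, $\p$ has rank $r=n-d$ at each of them. Let $e=(e_1,\dots,e_m)$ be elements of $\p$ that generate $\p\F$, and take $f$ from Lemma \ref{bertini}. Note that $\Delta\notin\p$.

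\step1{There is $s\in A\setminus\p$ with $s\p\subset f\F$.}
If $\Delta$ is a unit, Lemma \ref{rank} allows $s=1$. Let $\Delta\in\m$. By the same lemma, $\p\F$ and $f\F+\p^2\F$ agree at all primes not containing $\Delta$. So $\Delta^Ne_j\in f\F+(e)^2\F$ for some $N$. The ideal $(f,\Delta^{2N+1})+(e)^2$ is good, whence
$$\Delta^Ne\equiv B(e,e)+\Delta^{2N+1}b\pmod{fA}$$
for a symmetric bilinear map $B:A^m\times A^m\to A^m$ and some $b\in A^m$. The entries of $b$ lie in $\p$, since $\p$ is prime.

The implicit function theorem gives $u$, with entries in $\m$, such that $u=B(u,u)+\Delta b$. As $\mathrm{Id}-B(u,\cdot)$ is invertible, the entries of $u$ lie in $\Delta\p$. By Nakayama's lemma, $e'=e-\Delta^Nu$ still generates $\p\F$. Moreover
$$\bigl(\Delta^N\mathrm{Id}-B(e+\Delta^Nu,\cdot)\bigr)e'\equiv0\pmod{fA}.$$
The determinant $s$ of this matrix is congruent to $\Delta^{Nm}$ modulo $\p$, and it has the required property.

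\step2{Every ideal containing $\p$ is finitely generated.}
By Step 1 and Proposition \ref{div}, $s'\p\subset fA$ for some $s'\notin\p$. The ideal $(e,s')$ is good, so it contains $\p$. Since $\p$ is prime, $\p=(e)+s'\p=(e)$. Ideals strictly containing $\p$ are good.

\step3{$I$ is closed.}
As $P$ is minimal over $I\F$, we have $\p^k\F_P\subset I\F_P$ for some $k$. Recall Cohen's theorem that a ring whose primes are finitely generated is Noetherian. It applies to $A/\p^{k+1}$, so the completion $\F/\p^{k+1}\F$ is flat over that ring. Therefore
$$\bigl((I+\p^{k+1}):\p^k\bigr)\F=(I+\p^{k+1})\F:\p^k\F\not\subset P .$$
Thus $\p^kA_\p\subset(I+\p^{k+1})A_\p$. By Nakayama's lemma, $s''\p^k\subset I$ for some $s''\notin\p$.

A prime containing $I$ now contains $\p$ or $I+s''A$. In either case it is finitely generated. So $A/I$ is Noetherian and $I$ is closed, a contradiction.
\end{proof}

\section{Division by a Reduced Complete Intersection}

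In this section we assume (G) and prove Proposition \ref{div}.

\medskip
{\it Holomorphic approximation.} The scales $\delta,\eta,\theta$ run over the small numbers of the form $2^{-j}$. Put
$$T_\delta=\{z\in\C^n:\ |\Re z|<\rho,\ |\Im z|<\rho\delta\}.$$
Here $\rho\in(0,1)$ is independent of $\delta$, and will be decreased finitely many times without comment. A quantity is \emph{moderate} if it is $O(\delta^{-K})$ for some $K$, and \emph{negligible} if it is $O(h(C\delta))$ for some $C$. For functions on $T_\delta$ these bounds are meant uniformly.

Since $h(t)\le Ht\,h(Ht)$, a moderate multiple of a negligible quantity is negligible, and so is $\sum_{\eta\le\delta}h(C\eta)$. By Cauchy's estimates, both notions pass to derivatives of holomorphic functions. By (G), roots of negligible quantities are negligible.

A family of bounded holomorphic functions $g_\delta$ on $T_\delta$ is \emph{coherent} if $g_\delta-g_{2\delta}$ is negligible. The following is a standard form of Dyn'kin's description of $C^M$; see also \cite{BK}.

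\begin{Lemma}\label{approx}
A coherent family converges at real points to a function $g$ of class $C^M$. For each $\alpha$, the family $\partial^\alpha g_\delta$ is uniformly bounded on $T_\delta$, and $\partial^\alpha(g_\delta-g)$ is negligible at real points. Every $g\in A$ arises in this way.
\end{Lemma}
\begin{proof}
At real points, for $|\alpha|=k$,
$$|\partial^\alpha(g_\delta-g_{2\delta})|\le C^{k+1}k!\,\delta^{-k}h(C\delta)\le C_1^{k+1}k!\,m_{k+1}\delta .$$
The first two assertions follow by summing over scales.

Conversely, $g\in A$ has a $C^1$ extension $g^*$ with $|\db g^*(z)|\le Ch(C|\Im z|)$ \cite{Dy,FNRS}. On a bounded convex domain, $\db$ can be solved in $L^2$ with a constant depending only on the diameter \cite{H65}. So $\db v_\delta=\db g^*$ on $T_\delta$, with $\|v_\delta\|_{L^2}$ negligible. On a smaller tube, $|v_\delta|\le C(\delta^{-n}\|v_\delta\|_{L^2}+\delta\sup|\db v_\delta|)$ is negligible. Take $g_\delta=g^*-v_\delta$.
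\end{proof}

Fix $f$ as in Proposition \ref{div}, a germ $g\in f\F\cap A$, and coherent families $f_\delta,g_\delta$ for them. Let $\Delta_\delta$ be the corresponding minor of $f_\delta$.

\medskip
{\it Smallness on the complex zero set.} The next lemma is the central estimate.

\begin{Lemma}\label{generic}
For every integer $K\ge1$, $g_\delta$ is negligible on the set
$$\{z\in T_\delta:\ f_\delta(z)=0,\ |\Delta_\delta(z)|\ge\delta^K\}.$$
\end{Lemma}
\begin{proof}
Put $a=K+1$. For real $x,y$ define
$$P(x,\zeta)=\sum_{|\gamma|<2a}\frac{\partial^\gamma f(x)}{\gamma!}\zeta^\gamma,\qquad F=P(x,iy),\qquad J=\Bigl(\frac{\partial P_j}{\partial\zeta_k}(x,iy)\Bigr)_{j,k\le r}.$$
If $z=x+iy$ is as in the statement, Taylor's formula shows that $(x,y,\delta)$ lies in
$$S=\{(x,y,s):\ s>0,\ |y|\le s,\ |F|\le Cs^{2a},\ |\det J|\ge s^K/2\}.$$

\step1{Reduction to a chart.}
Apply Lemma \ref{res} in $\R^{2n+1}$ to the nonzero functions among $s$, $s^K$, $s^{2a}$, the $y_j$, and the real and imaginary parts of the $F_j$ and of $\det J$. The map $\varphi$ is proper and surjective. So it suffices to prove the estimate when $(x,y,\delta)=\varphi(t^*)$, with $t^*$ in a small neighborhood of a given point of $\varphi^{-1}(0)$. We may assume that this point is adherent to $\varphi^{-1}(S)$, and that it is the center $t=0$ of a chart as in Lemma \ref{res}.

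Regard all functions as functions of $t$. As the monomials are totally ordered, the inequalities defining $S$ force divisibility. Namely,
$$v=y/s,\qquad F/s^{2a},\qquad E=s^KJ^{-1}$$
are of class $C^M$ near $0$. Also $s=t^\alpha e(t)$, with $\alpha\ne0$ and $e$ a unit.

\step2{A formal parametrization.}
For $w\in\C^r\times\{0\}\subset\C^n$ we have
$$P(x,iy+s^aw)=s^aJw+s^{2a}Q(t,w),$$
where $Q$ is a polynomial in $w$ with $C^M$ coefficients and $Q(t,0)=F/s^{2a}$. For a holomorphic or formal map $u$, let
$$R[u](x,s,\zeta)=\int_0^1\frac{(1-\lambda)^{2a-1}}{(2a-1)!}\,d^{2a}u(x+\lambda s\zeta)(\zeta,\dots,\zeta)\,d\lambda .$$
Put $\zeta=iv+s^Kw$ and
\begin{equation}\label{theta}
\Theta(t,w)=w+sE\bigl(Q(t,w)+R[f](x,s,\zeta)\bigr).
\end{equation}
By Taylor's formula, $f(x+s\zeta)=s^aJ\Theta$ as formal series in $(t,w)$. The equation $\Theta=0$ has a unique formal solution $w(t)$ with $w(0)=0$. The resulting series $\hat z=x+s\zeta$ satisfies $f\circ\hat z=0$. Since $g\in f\F$, also $g\circ\hat z=0$.

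\step3{Holomorphic parametrizations.}
In \eqref{theta}, replace $f,x,v,e,E$ and the coefficients of $Q$ by their approximants at scale $\eta$, with $s_\eta=t^\alpha e_\eta$. Call the result $\Theta_\eta$. Fix $c\in(0,1)$ small and let
$$\Omega_\eta=\{t\in\C^{2n+1}:\ |\Re t|<c,\ |\Im t|<c\eta,\ |t^\alpha|<c\eta\}.$$
For $t\in\Omega_\eta$ and $|w|\le1$, all points at which $f_\eta$ is evaluated lie in $T_\eta$. The map $w\mapsto w-\Theta_\eta(t,w)$ and its derivative are $O(\eta)$. It is thus a contraction of the unit ball, with a fixed point $w_\eta(t)$ that is holomorphic in $t$. Set
$$z_\eta=x_\eta+s_\eta(iv_\eta+s_\eta^Kw_\eta),\qquad u_\eta=g_\eta\circ z_\eta .$$
The fixed point depends on the contraction in a Lipschitz way, so
\begin{equation}\label{coh}
|u_\eta|\le C,\qquad |u_\eta-u_{2\eta}|\le Ch(C\eta)\qquad\text{on }\Omega_\eta.
\end{equation}

Now let $|t^*|<c/2$ be as in Step 1, so that $|(t^*)^\alpha|\le C\delta$. Fix a power of two $L$, independent of $t^*$ and $\delta$, with $2^{|\alpha|}|(t^*)^\alpha|<cL\delta$. For $\eta=L\delta$ the value $f_\eta(z)$ is negligible. By Taylor's formula and Lemma \ref{approx}, so is $F+\delta^{2a}R[f_\eta](x,\delta,iv)$ at $t^*$. Hence $\Theta_\eta(t^*,0)$, $w_\eta(t^*)$ and $z_\eta(t^*)-z$ are negligible. It follows that $g_\delta(z)-u_{L\delta}(t^*)$ is negligible, and it remains to bound $u_{L\delta}(t^*)$.

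Number the variables so that $\alpha_1>0$ and $|t_1^*|\le C\delta^{1/|\alpha|}$. Write $t=(t_1,t')$ and $U_\eta(\tau)=u_\eta(\tau,t^{*\prime})$.

\step4{Each Taylor coefficient $U_{\eta,k}$ of $U_\eta$ at $0$ tends to zero with $\eta$.}
At a real point $(0,t')$ we have $s_\eta=0$, $w_\eta=0$ and $\partial_w\Theta_\eta=\mathrm{Id}$. Implicit differentiation therefore expresses $\partial^\gamma u_\eta(0,t')$ as a universal polynomial in two sets of quantities. These are the derivatives at $(0,t')$ of $s_\eta,x_\eta,v_\eta,E_\eta$ and the coefficients of $Q_\eta$, and the derivatives of $f_\eta,g_\eta$ at $x_\eta(0,t')$.

As $\eta\to0$, this converges uniformly for $|t'|<c$ to the same polynomial $b_\gamma(t')$ in the derivatives of the original functions. Thus $b_\gamma$ is of class $C^M$, and $\partial_{t'}^{\gamma'}b_\gamma=b_{\gamma+(0,\gamma')}$. The same computation with formal series gives $b_\gamma(0)=\partial^\gamma(g\circ\hat z)(0)=0$ for all $\gamma$. By quasi-analyticity, every $b_\gamma$ vanishes identically.

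\step5{$|U_\eta(\tau)|\le Ch(C\eta)$ for $|\tau|\le c\eta^2$.}
Each $U_\theta$ is holomorphic for $|\tau|<c\theta$. By Step 4, \eqref{coh} and Cauchy's estimates, for $k<l$,
$$|U_{\eta,k}|\le\sum_{\theta\le\eta}Ch(C\theta)\Bigl(\frac2{c\theta}\Bigr)^k\le C_1^{l+1}m_l\,\eta^{l-k}.$$
For $k\ge l$ we use $|U_{\eta,k}|\le C(c\eta)^{-k}$. Since $m_l\ge1$, summation gives $|U_\eta(\tau)|\le C_2^{l+1}m_l\eta^l$. Take the infimum over $l$.

\step6{Propagation to $t_1^*$.}
Let $\eta=L\delta$. If $\tau$ is within $c\eta/4$ of the segment from $0$ to $t_1^*$, then $|\tau|\le\max(c\eta/2,2|t_1^*|)$. By the choice of $L$, we have $(\tau,t^{*\prime})\in\Omega_\eta$. So $U_\eta$ is holomorphic and uniformly bounded on this neighborhood of the segment.

Apply the three circles theorem at $0$ with radii $c\eta^2$, $c\eta/16$, $c\eta/4$. Then apply it with radii $c\eta/16$, $c\eta/8$, $c\eta/4$ at points spaced $c\eta/16$ apart along the segment. There are at most $C\eta^{1/|\alpha|-1}$ such points, and each application halves the exponent. We obtain
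$$|U_\eta(t_1^*)|\le Ch(C\eta)^\lambda,\qquad \lambda\ge\frac{2^{-C\eta^{1/|\alpha|-1}}}{\log(1/\eta)} .$$
By (G) with $\beta=1-\frac1{2|\alpha|}$, this bound is negligible. All constants are independent of $t^*$.
\end{proof}

We next remove the restriction on $\Delta_\delta$. The lower bound used for this is of the kind studied in \cite{BN}.

\begin{Lemma}\label{small}
$g_\delta$ is negligible on $\{z\in T_\delta: f_\delta(z)=0\}$.
\end{Lemma}
\begin{proof}
If $\Delta(0)\ne0$, this is Lemma \ref{generic}. Otherwise choose $n-r-1$ linear forms $\ell$ such that $(f,\Delta,\ell)\F$ has finite codimension $q$. This ideal contains $\m^q$, so it is also generated by the Taylor polynomial $P_0$ of degree $q$ of $(f,\Delta,\ell)$.

Regard the coefficients of a polynomial map $P(w)$ of degree at most $q$, near $P_0$, as variables. By the holomorphic preparation theorem, the germs in $(w,P)$ modulo the components of $P(w)$ form a module with $q$ generators over the germs in $P$. The Cayley--Hamilton theorem then gives polynomials $\chi_j(w_j;P)$, monic of degree $q$ in $w_j$, with $|\chi_j|\le C|P(w)|$ near $(0,P_0)$. For small fixed $c$, each $\chi_j$ has modulus at least $c'\delta^q$ on some circle about $0$ of radius between $c\delta$ and $2c\delta$. So $|P|\ge c''\delta^q$ on the whole boundary of a polydisc $\Pi$ with such radii.

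Let $f_\delta(z_0)=0$. Take for $P$ the Taylor polynomial at $z_0$ of $(f_\delta,\Delta_\delta,\ell-\ell(z_0))$. It is close to $P_0$ when $\rho$ and $\delta$ are small, and the remainder on $\Pi$ is $O(\delta^{q+1})$. The analytic set $Z=\{f_\delta=0,\ \ell=\ell(z_0)\}$ is given by $n-1$ equations, so it has no isolated points. On $Z\cap(z_0+\partial\Pi)$ we have $|\Delta_\delta|\ge\delta^{q+1}$. Lemma \ref{generic} and the maximum principle on $Z$ give the result.
\end{proof}

{\it Division with bounds.} Let $\iota=\iota_\delta$ be contraction with $f_\delta$ on the exterior algebra of $\C^r$, with basis $e_1,\dots,e_r$. We write $\equiv$ for equality up to a negligible family. Put $N=2n+1$ and $\kappa=4N$.

\begin{Lemma}\label{koszul}
Let $a$ be a moderate holomorphic family with values in $\Lambda^p\C^r$, where $p=0$ or $1$. If $p=0$, assume that $a$ is negligible on $\{f_\delta=0\}$. If $p=1$, assume that $\iota a\equiv0$. Then $\Delta_\delta^\kappa a\equiv\iota b$ for a moderate holomorphic family $b$ with values in $\Lambda^{p+1}\C^r$.
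\end{Lemma}
\begin{proof}
We omit the index $\delta$. The exponent $K$ may change from line to line.

\step1{We may replace $\Delta^\kappa a$ by a family $a'$ with $\iota a'\equiv0$ and $|a'|\le\delta^{-K}|f|^N+\varepsilon$, where $\varepsilon$ is negligible.}
Where $\Delta\ne0$, the functions $f_1,\dots,f_r,z_{r+1},\dots,z_n$ are local coordinates. Let $D=\sum e_j\wedge\partial/\partial f_j$ and $L=\iota D+D\iota$. Then $L$ commutes with $\iota$, and it equals $p+\sum f_j\,\partial/\partial f_j$ on $\Lambda^p$. Write $\prod_{k=1}^N(1-L/k)=1-S(L)L$ with $S$ a polynomial, and put
$$a'=\Delta^\kappa\prod_{k=1}^N(1-L/k)\,a .$$
Then $\Delta^\kappa a-a'=\iota(\Delta^\kappa S(L)Da)+\Delta^\kappa S(L)D\iota a$. The factor $\Delta^{2N}$ already clears all denominators in these operators. So the first term is $\iota$ of a moderate holomorphic family, the second is negligible, and $\iota a'\equiv0$. Moreover $|a'|\le\delta^{-K}|\Delta|^{2N}$.

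Fix $z$ and let $\sigma=c\delta|\Delta(z)|^2$. If $|f(z)|\ge\sigma/4$, the last inequality gives the required bound. Suppose $|f(z)|<\sigma/4$. The first and second derivatives of $f$ are bounded. So, with $z_{r+1},\dots,z_n$ fixed, $f$ has a local inverse through $z$ on the ball of radius $\sigma$ about $f(z)$. Restrict $a$ to the line $\lambda\mapsto\lambda f(z)$ in these coordinates. We get a series $\sum a_j\lambda^j$ with $|a_j|\le\delta^{-K}(2|f(z)|/\sigma)^j$, and $L$ multiplies its $j$th term by $p+j$. The product kills the terms with $1\le p+j\le N$. A term with $p+j=0$ is negligible by hypothesis. The remaining terms have $j\ge N$, and they contribute at most $\delta^{-K}|\Delta|^\kappa(|f|/\sigma)^N$ to $a'(z)$. This proves the bound.

\step2{H\"ormander's Koszul argument \cite{H67}.}
By (G) there is a negligible constant $f_0>0$ with $f_0^{N+1}\ge\varepsilon+\sup|\iota a'|$. Add a basis vector $e_0$, put $\tilde f=(f_0,f)$, and let $\tilde\iota$ be contraction with $\tilde f$. Then $\tilde a=a'-(\iota a'/f_0)e_0$ satisfies $\tilde\iota\tilde a=0$ and $|\tilde a|\le\delta^{-K}|\tilde f|^N$.

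Work in the exterior algebra on the $e_j$ and the $d\bar z_j$, where $\tilde\iota$ and $\db$ anticommute. Put
$$\chi=|\tilde f|^{-2}\sum_{j=0}^r\bar f_je_j,\qquad u_k=\chi\wedge(\db\chi)^k\wedge\tilde a .$$
Then $\tilde\iota u_0=\tilde a$, $\db u_k=\tilde\iota u_{k+1}$ and $u_{n+1}=0$. For $k\le n$, the bound $|u_k|\le C|\tilde a||\tilde f|^{-2k-1}$ is moderate. Starting from $v_{n+1}=0$, solve $\db v_k=u_k+\tilde\iota v_{k+1}$ on $T_\delta$ for $k=n,\dots,1$. Each right side is $\db$-closed, so there are solutions of moderate $L^2$ norm \cite{H65}.

Now $\tilde b=u_0+\tilde\iota v_1$ is holomorphic, it is moderate on a smaller tube, and $\tilde\iota\tilde b=\tilde a$. Write $\tilde b=b+e_0\wedge b'$ with $b,b'$ free of $e_0$. Then $a'=\iota b+f_0b'\equiv\iota b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{div}]
By Lemmas \ref{small} and \ref{koszul}, $\Delta_\delta^\kappa g_\delta\equiv\iota_\delta b_\delta$ with $b_\delta$ moderate. The families $f_\delta,g_\delta,\Delta_\delta$ are coherent, so $\iota_\delta(b_\delta-b_{2\delta})\equiv0$. By Lemma \ref{koszul} again, $\Delta_\delta^\kappa(b_\delta-b_{2\delta})\equiv\iota_\delta d_\delta$ with $d_\delta$ moderate. For a fixed small $\delta_0$, put
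$$b^*_\delta=\Delta_\delta^\kappa b_\delta-\iota_\delta\sum_{\delta\le\eta\le\delta_0}d_\eta .$$
The sum is moderate, so $b_\delta^*-b^*_{2\delta}\equiv\Delta_\delta^\kappa(b_\delta-b_{2\delta})-\iota_\delta d_\delta\equiv0$. Thus $b_\delta^*$ is coherent, and $\iota_\delta b^*_\delta\equiv\Delta_\delta^{2\kappa}g_\delta$. Letting $\delta\to0$ gives $\Delta^{2\kappa}g\in fA$. The exponent does not depend on $g$.
\end{proof}

\section{A Non-Closed Ideal}

\begin{proof}[Proof of Theorem \ref{noeth}, $(3)\Rightarrow(1)$]
Assume that (3) holds and (G) fails. Let $\nu(T)=\#\{j:\mu_j\le T\}$ and $\omega(T)=-\log h(1/T)=\int_1^T\nu(t)\,dt/t$. Then $\omega(T)\le\nu(T)\log T$ and $\omega(eT)\ge\nu(T)$. So the failure of (G) gives $\beta\in(0,1)$ such that, for every $L>1$,
\begin{equation}\label{bad}
\nu(LT)<\exp(T^\beta)\,\nu(T)\qquad\text{for some arbitrarily large }T.
\end{equation}
Fix $k$ with $1/k<1-\beta$, and write $\phi=y-ix^k$. Given $L$, take $T$ large satisfying \eqref{bad}, and put
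$$p=\nu(T),\qquad q=\nu(LT),\qquad \delta=1/(LT),\qquad\xi=\delta^{1/k}.$$
Note that $h(\delta)=m_q\delta^q$. All constants below are independent of $L$ and $T$.

\step1{There is a function $u$ supported in $[2\xi,4\xi]$ with $u(3\xi)=m_p(eT)^{-p}$ and $\|u^{(j)}\|_\infty\le j!\,m_j$ for $j\le q$.}
Let $a_j=1/(pT)$ for $1\le j\le p$, and $a_j=1/(j\mu_j)$ for $p<j\le q$. By \eqref{bad}, $\sum a_j\le(1+T^\beta)/T<\xi/2$. Convolve the indicator function of $[5\xi/2,7\xi/2]$ with the uniform probability densities on the intervals $[-a_j,a_j]$, and multiply by $m_p(eT)^{-p}$. The $j$th derivative is bounded by $m_p(eT)^{-p}/(a_1\cdots a_j)$. This is at most $j!\,m_j$, because $p^j\le e^pj!$ and $m_p\le T^{p-j}m_j$ for $j\le p$.

\step2{A formally divisible function.}
Define a real analytic function $v$ by its Fourier transform,
$$\hat v(s)=\hat u(s)\,e^{-\delta|s|}\sum_{j<q}\frac{(\delta|s|)^j}{j!}.$$
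The multiplier is at most $1$. For $l>q$, its product with $|s|^{l-q}$ is at most $\delta^{q-l}l!/q!$. Since $m_q\delta^q\le m_l\delta^l$, we get $\|v^{(l)}\|_{L^2}\le l!\,m_l$ for all $l$.

One minus the multiplier equals $\frac1{(q-1)!}\int_0^\delta|s|^q\eta^{q-1}e^{-\eta|s|}d\eta$. The restrictions of $e^{-\eta|s|}$ to the two half-lines are the Fourier transforms of $\pm i/(2\pi(x\pm i\eta))$. Hence, with integrals taken against area on the rectangle $D=[2\xi,4\xi]+i[-\delta,\delta]$,
$$u(x)-v(x)=\int_D\frac{w(\zeta)}{x-\zeta},\qquad\text{where } |w(\zeta)|\le q\,m_q|\Im\zeta|^{q-1}.$$
In particular, $\int_D|w|\le Ch(\delta)$ and $\int_D|w|/|\Im\zeta|\le Ch(\delta)/\delta$. Put
$$g(x,y)=v(x)+\int_Dw(\zeta)\,\frac{x^k-\zeta^k}{x-\zeta}\,\frac{i}{y-i\zeta^k}.$$
For $\zeta\in D$ and real $y$, we have $|y-i\zeta^k|\ge\Re\zeta^k\ge\delta$. Also $h(\delta)\delta^{-l-1}\le m_{l+1}$. So, for a fixed $B$, the functions $g$ remain bounded in the Banach space $X$ of smooth functions on $[-1,1]^2$ with norm $\sup|\partial^\alpha g|/(B^{|\alpha|}|\alpha|!\,m_{|\alpha|})$.

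Each $g$ is analytic at $0$, and $g(x,ix^k)=u(x)=0$ for small real $x$. Thus $g$ lies in the closed subspace $X_0\subset X$ of functions formally divisible by $\phi$.

\step3{A uniform estimate.}
For $f\in X_0$, let $S_lf(x)=\sum_{j\le l}\partial_y^jf(x,0)(ix^k)^j/j!$. By (3), $f=\phi f_1$ with $f_1\in A_2$, and the sum telescopes to $-(ix^k)^{l+1}\partial_y^lf_1(x,0)/l!$. So, for some integer $C$,
\begin{equation}\label{baire}
|S_lf(x)|\le C^{l+1}m_l\,x^{kl}\qquad(l\ge0,\ 0<x\le1/C).
\end{equation}
For each $C$ this condition defines a closed absolutely convex subset of $X_0$. By Baire's theorem one of these sets contains a ball about $0$. Hence a single $C$ works for all the functions $g$ of Step 2.

\step4{Conclusion.}
Summing a geometric progression gives
$$S_lg(x)=u(x)-\int_D\frac{w(\zeta)}{x-\zeta}\Bigl(\frac x\zeta\Bigr)^{k(l+1)}.$$
At $x=3\xi$ the integral is at most $C^{l+1}h(\delta)/\delta\le C^{l+1}m_{l+1}\delta^l$ in modulus. Taking $l=p$ and using \eqref{baire}, we get
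$$m_p(eT)^{-p}=u(3\xi)\le C^{p+1}m_p(LT)^{-p}.$$
Thus $L\le eC^2$, whereas $L$ was arbitrary.
\end{proof}

\section{A Function That Extends along No Non-Real Curve}

The construction is a lacunary series, in the spirit of Carleman's proof that the Taylor map is not onto; see \cite{Th}.

\begin{proof}[Proof of Theorem \ref{nonext}]
Let $i(j)\in\{1,\dots,n\}$ be congruent to $j$ modulo $n$. For numbers $\lambda_1=1$ and $\lambda_{j+1}\ge2\lambda_j$ to be chosen, put
$$\Psi(x)=\sum_{j\ge1}c_j\bigl(1-\cos\lambda_jx_{i(j)}\bigr),\qquad c_j=\frac1{\lambda_j}\inf_l\frac{l!\,m_l}{\lambda_j^l}.$$
Let $\Psi_j$ be the $j$th partial sum, an entire function. The derivatives of order $l$ of $\Psi-\Psi_j$ are bounded on $\R^n$ by $4\,l!\,m_l/\lambda_{j+1}$. Thus $\Psi\in C^M(\R^n)$, and its Hessian at $0$ is positive definite. For every $\varepsilon>0$ we have $m_l\ge c(\varepsilon)\varepsilon^{-l}$, and therefore
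\begin{equation}\label{lower}
c_j\ge c(\varepsilon)\lambda_j^{-1}e^{-\varepsilon\lambda_j}.
\end{equation}

\step1{Choice of the frequencies.}
Let $\mathcal K$ be the set of smooth $F:[-1,1]\to\C$ with $F(0)=0$ and $|F^{(l)}|\le l!\,\widetilde m_l$ for all $l$. Suppose $\lambda_1,\dots,\lambda_j$ have been chosen. The functions $F-\Psi_j\circ\gamma$, with $F\in\mathcal K$ and $\gamma\in\mathcal K^n$, are of class $C^\wM$. By Ascoli's theorem they form a compact subset of $C^\infty[-1,1]$.

By compactness and quasi-analyticity there are $k_j$ and $\eta_j>0$ with the following property. Any of these functions whose derivatives at $0$ up to order $k_j$ are bounded by $\eta_j$ is itself bounded by $1$ on $[-1,1]$. Choose $\lambda_{j+1}$ so large that, for all $\gamma\in\mathcal K^n$, the derivatives at $0$ up to order $k_j$ of the formal series $(\Psi-\Psi_j)\circ\gamma$ are bounded by $\eta_j$. The bound on $\Psi-\Psi_j$ allows this regardless of the later choices.

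\step2{Conclusion.}
Let $\gamma$ be as in the theorem, and let $F\in\wA_1$ have Taylor series $\Psi\circ\gamma$. After rescaling the variable, $F\in\mathcal K$ and $\gamma\in\mathcal K^n$. By Step 1, $|F-\Psi_j\circ\gamma|\le1$ on $[-1,1]$ for every $j$. Subtracting consecutive terms gives
$$c_j\bigl|1-\cos\lambda_j\gamma_{i(j)}(t)\bigr|\le2\qquad(j\ge2,\ |t|\le1).$$
If $\Im\gamma_i(t)\ne0$ for some $i$ and $t$, then by \eqref{lower} the left side is unbounded along the $j$ with $i(j)=i$. So $\gamma$ is real.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBNZ} F. Acquistapace, F. Broglia, M. Bronshtein, A. Nicoara, N. Zobin. Failure of the Weierstrass preparation theorem in quasi-analytic Denjoy-Carleman rings. {\em Adv. Math.}, 258:397--413, 2014.

\bibitem{BK} A. Belotto da Silva, A. Kiro. Division and noetherianity in quasianalytic Denjoy-Carleman classes. arXiv:2610.40265, 2026.

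\bibitem{BM88} E. Bierstone, P. D. Milman. Semianalytic and subanalytic sets. {\em Publ. Math. IH\'ES}, 67:5--42, 1988.

\bibitem{BM} E. Bierstone, P. D. Milman. Resolution of singularities in Denjoy-Carleman classes. {\em Selecta Math.}, 10:1--28, 2004.

\bibitem{BN} G. Binyamini, D. Novikov. Multiplicity operators. {\em Israel J. Math.}, 210:101--124, 2015.

\bibitem{Ch} C. L. Childress. Weierstrass division in quasianalytic local rings. {\em Canad. J. Math.}, 28:938--953, 1976.

\bibitem{De} J.-P. Demailly. On the Ohsawa-Takegoshi-Manivel $L^2$ extension theorem. In {\em Complex analysis and geometry}, Progr. Math. 188, 47--82. Birkh\"auser, 2000.

\bibitem{Dy} E. M. Dyn'kin. Pseudoanalytic extension of smooth functions. The uniform scale. {\em Amer. Math. Soc. Transl. (2)}, 115:33--58, 1980.

\bibitem{El} A. Elkhadiri. Some non noetherian $C^\infty$ quasianalytic local rings. arXiv:1710.01228, 2017.

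\bibitem{Fl} H. Flenner. Die S\"atze von Bertini f\"ur lokale Ringe. {\em Math. Ann.}, 229:97--111, 1977.

\bibitem{FNRS} S. F\"urd\"os, D. N. Nenning, A. Rainer, G. Schindl. Almost analytic extensions of ultradifferentiable functions with applications to microlocal analysis. {\em J. Math. Anal. Appl.}, 481:123451, 2020.

\bibitem{H65} L. H\"ormander. $L^2$ estimates and existence theorems for the $\db$ operator. {\em Acta Math.}, 113:89--152, 1965.

\bibitem{H67} L. H\"ormander. Generators for some rings of analytic functions. {\em Bull. Amer. Math. Soc.}, 73:943--949, 1967.

\bibitem{Ma} H. Matsumura. {\em Commutative algebra}, second edition. Benjamin/Cummings, 1980.

\bibitem{Ni} {\em Non-Noetherianity of Denjoy-Carleman rings of germs}. Preprint, arXiv:1108.0036, 2011.

\bibitem{PR} A. Parusi\'nski, J.-P. Rolin. A note on the Weierstrass preparation theorem in quasianalytic local rings. {\em Canad. Math. Bull.}, 57:614--620, 2014.

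\bibitem{Ro} C. Rotthaus. On the approximation property of excellent rings. {\em Invent. Math.}, 88:39--63, 1987.

\bibitem{Th} V. Thilliez. On quasianalytic local rings. {\em Expo. Math.}, 26:1--23, 2008.

\bibitem{Th2} V. Thilliez. Smooth solutions of quasianalytic or ultraholomorphic equations. {\em Monatsh. Math.}, 160:443--453, 2010.

\bibitem{To} J.-C. Tougeron. {\em Id\'eaux de fonctions diff\'erentiables}. Springer, 1972.

\bibitem{Wh} H. Whitney. Local properties of analytic varieties. In {\em Differential and combinatorial topology}, 205--244. Princeton Univ. Press, 1965.

\end{thebibliography}

\end{document}
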